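# An Almost Optimal Quantum Algorithm for Maximum Matching in General Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a quantum algorithm that finds a maximum matching in a general $n$-vertex graph in $n^{3/2+o(1)}$ time, given adjacency-matrix or adjacency-list access. The bound counts queries, gates, classical computation, and all writes to QRAM. It matches the $\Omega(n^{3/2})$ lower bound for the adjacency-matrix model up to a factor $n^{o(1)}$, whereas classical algorithms need $\Omega(n^2)$ time. Earlier quantum algorithms for general graphs take at least quadratic time on dense inputs, and the recent $\widetilde O(n^{3/2})$ upper bound counts only queries. As a consequence, a maximum-weight matching with integer weights up to $W$ can be found in $Wn^{3/2+o(1)}$ time. The algorithm collects $\widetilde O(n)$ edges that contain a maximum matching, using $\widetilde O(n)$ Grover searches, each confined to the neighbors of one vertex.

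## 1 Introduction

Given a simple undirected graph $G=(V,E)$ with $n$ vertices and $m$ edges, the *maximum matching* problem asks for a largest set of pairwise disjoint edges. We write $\nu(G)$ for its size. Edmonds [12] gave the first polynomial-time algorithm, and Micali and Vazirani [20] achieved $O(m\sqrt n)$ time. In 2026, Li, Li, and Zhang [17] reached $n^{2+o(1)}$ and OpenAI [22] reached $(n+m)^{1+o(1)}$. A classical algorithm can do little better, since it may have to read a constant fraction of its input.

A quantum algorithm need not read its input. Connectivity, minimum spanning trees, and single-source shortest paths all take $\widetilde O(n^{3/2})$ quantum time [11], where $\widetilde O$ hides polylogarithmic factors. Matching has resisted a similar treatment. Dörn [9] obtained $\widetilde O(n\sqrt m)$ time. Mirsohi, Irani, and Goodrich [21] obtained $\widetilde O(nm^{2/3}\log W)$ time for maximum-weight perfect matching. On unweighted graphs, neither improves polynomially on the new classical bound.

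More is known if only queries are counted. Lu, Ren, Liu, and Tang [19] recently showed that $\widetilde O(n^{3/2})$ adjacency-matrix queries suffice, matching the lower bound of [4, 26]. Their algorithm optimizes over an exponentially large family of dual solutions and has no comparable time bound. Appendix A reviews this line of work.

We show that a maximum matching can be found in $n^{3/2+o(1)}$ *time*. This determines the exponent of the quantum time complexity of the problem in the adjacency-matrix model. It also gives a polynomial speedup over every classical algorithm in that model.

### 1.1 The Input Oracle and the QRAM Model

Each vertex has a *list* of at most $n$ entries. Every entry is blank or names a neighbor, and every neighbor appears once. This covers both adjacency lists and rows of the adjacency matrix. An oracle returns any entry and may be called in superposition. Working memory is a quantum random access memory (QRAM), which is written classically and read coherently at polylogarithmic cost.

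As in [1, 2, 11], the input is present when the computation starts. The accounting in [21] also charges for loading it, which rules out any sublinear running time. We charge for everything other than that initial loading.

### 1.2 Main Result and Technical Contributions

Our main result, Theorem 2, finds a maximum matching with high probability in $n^{3/2+o(1)}$ time. Theorem 3 deduces a bound of $Wn^{3/2+o(1)}$ for maximum-weight matching.

The algorithm has $O(\log n)$ phases. Each runs a procedure, **Gap Halving**, that grows a sparse subgraph $H$ until the gap $\nu(G)-\nu(H)$ falls from below $2K$ to below $K$. It alternates between two routines. **Barrier Maintenance** keeps a certificate that $H$ has no much larger matching. **Edge Sampling** adds to $H$ some edges of $G$ that violate the certificate.

| Work in one phase | $K\le\sqrt n$ | $K>\sqrt n$ |
|---|---|---|
| Grover searches in Edge Sampling | $\widetilde O(n^{3/2})$ | $\widetilde O(n^{3/2})$ |
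| Grover searches in Barrier Maintenance | $\widetilde O(n^{3/2})$ | $\widetilde O(n^{3/2})$ |
| Classical computation | $Kn^{1+o(1)}$ | $n^{2+o(1)}/K$ |

*Table 1: Running times of the parts of Gap Halving.*

The first contribution is the sampling rule. The certificate labels the vertices and changes many times. We keep polylogarithmically many partitions and, at random times, split one of them according to the labels. A pair of vertices is examined only when a partition separates it, so it suffices to search from the smaller side of each split. The whole history of the partitions fits in $\widetilde O(n)$ bits. A union bound over histories then shows that only $\widetilde O(n)$ edges are ever added.

The second contribution deals with blossoms. Every vertex that enters a blossom of the certificate costs a search, and a single augmentation can destroy blossoms covering most of the graph. We use only vertices that a small family of maximum matchings can expose. This limits the total destruction in a phase to $O(n)$ vertices. A rounding argument lets us extend such a certificate after each new edge by a plain graph search.

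Several ingredients come from earlier work:

- Doubling sampling probabilities is Clarkson's method [8], applied to matching by Assadi [3]. The union bound is an Occam argument [6].
- Summing certificate charges over a fixed optimum appears in [17, 19], and [19] also relies on short descriptions of duals.
- Our allocations, and the term *bin*, are adapted from the ledgers of [22].
- We also use the smaller-half rule [14], forest rounding [16], and lazy recomputation [13].

On subgraphs with $\widetilde O(n)$ edges we call the classical algorithms of [7, 22] as black boxes. Without the recent preprint [22], our bound is still $n^{7/4+o(1)}$ (Section 4.2). Appendix B states the imported results.

## 2 Our Quantum Gap Halving Procedure

### 2.1 Bins and Barriers

All subgraphs have vertex set $V$. A matching *exposes* the vertices it does not cover. The *deficiency* of $H$ is $\operatorname{def}(H)=n-2\nu(H)$. Let $D$ be the set of vertices exposed by some maximum matching of $H$. Let $A$ be the set of their neighbors outside $D$, and let $U=V\setminus(D\cup A)$. The components of $H[D]$ are the *bins* of $H$.

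**Fact 1 (Gallai–Edmonds; see [18]).** *Every bin has odd size, and deleting any one of its vertices leaves a graph with a perfect matching. A matching is maximum if and only if it consists of a perfect matching of $U$, a matching of $A$ into distinct bins, and, inside each bin, a matching of all but one vertex. In particular, $\operatorname{def}(H)$ is the number of bins minus $|A|$.*

**Definition 1.** A *barrier* consists of disjoint odd sets, called *blocks*, and a set of IN vertices outside them. Vertices in blocks are OUT, and the remaining vertices are UNLABELED. Put $\ell(v)=1,-1,0$ for OUT, IN, and UNLABELED vertices, respectively. The *value* of the barrier is the number of blocks minus the number of IN vertices. The *charge* of a pair is

$$
d(uv)=\begin{cases}0&\text{if $u$ and $v$ lie in the same block,}\\ -\ell(u)-\ell(v)&\text{otherwise.}\end{cases}
$$

The barrier is *valid* for $H$ if every edge of $H$ has nonnegative charge. It is *clean* if no edge of $G$ joins two different blocks.

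**Lemma 1.** *For every barrier and every matching $M$, we have $\sum_{e\in M}d(e)\le n-2|M|-\text{value}$.*

*Proof.* The sum is the number of covered IN vertices minus the number of OUT vertices matched outside their own block. Every block is odd, so it contains an exposed vertex or a vertex matched outside it. There are $n-2|M|$ exposed vertices. ∎

### 2.2 Procedure Overview

Gap Halving receives an integer $1\le K\le n/2$ and a matching $H\subseteq G$ with $\nu(G)-\nu(H)<2K$. We assume throughout that $n$ is sufficiently large. Put $h=\lceil\log_2 n\rceil$, let $R$ be the least power of two that is at least $1000h$, and set

$$
T=\lceil 3Rn/K\rceil,\qquad J=\lceil\log_2T\rceil .
$$

Let $L$ be the least odd integer that is at least $4n/K$. Then $KL\le5n$.

The procedure runs $T$ *rounds*. In each, Barrier Maintenance supplies a barrier, and then Edge Sampling inserts edges into $H$. Barrier Maintenance also *opens panels*, which are vertex sets on which sampling starts afresh. The first panel is $V$. Its work is divided into *epochs*, and it follows one of two update rules, described in Section 2.4. We use the *closure rule* if $K\le\sqrt n$ and the *removal rule* otherwise.

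**Lemma 2.** *Suppose Edge Sampling inserts $b$ edges of $G$, chosen arbitrarily. Then Barrier Maintenance has the following properties.*

*(a) In every round the barrier is valid for $H$ and clean, and its value is at least $\operatorname{def}(H)-K$.*

*(b) The panels have total size at most $22n$. If $u$ and $v$ share a block in some round, then $d(uv)=0$ in all later rounds until a panel containing both is opened.*

*(c) It performs $O(n)$ searches of single lists and inserts $O(n)$ edges of its own.*

*(d) There are $O(K)$ epochs under the closure rule and $O(1+(n+b)/K)$ under the removal rule. Each epoch takes $(n+b)^{1+o(1)}$ classical time and changes each label $O(1)$ times.*

### 2.3 Overview of Edge Sampling

Each panel $P$ has two *items* $(P,v,+)$ and $(P,v,-)$ for every $v\in P$. Their *signed labels* are $\ell(v)$ and $-\ell(v)$. We keep $JR$ partitions of the items, indexed by $(j,r)\in[J]\times[R]$. When a panel is opened, its items form one new class in every partition.

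In each round, after the barrier is fixed, we choose partition $(j,r)$ with probability $2^{-j}/R$. With the remaining probability we choose none. We *refine* the chosen partition by splitting every class according to signed label. One largest part of each class *stays*, and the items in the other parts *move*.

Let $u<v$ be vertices of $P$. A partition *separates* $uv$ in $P$ when it first puts $(P,u,+)$ and $(P,v,-)$ into different classes. This happens in the first round after the opening of $P$ in which the partition is chosen and $\ell(u)+\ell(v)\ne0$. If $\ell(u)+\ell(v)=1$ in that round, then $uv$ receives a *strike* in $P$. In this case one end is OUT, the other is UNLABELED, and $d(uv)=-1$.

For each panel index, each pair $e$, and each $k\le2h$, there is an independent coin $(P,e,k)$ that is heads with probability

$$p_k=2^{k-2h}.$$

When an edge $e$ of $G$ receives its $k$th strike in $P$, we insert it into $H$ if this coin is heads.

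An edge receives at most one strike per round in each panel. Once it is in $H$ it receives no more, because barriers are valid. Since $p_{2h}=1$, no edge receives more than $2h$ strikes in a panel.

### 2.4 Overview of Barrier Maintenance

Call $F\subseteq V$ *fundable* in a graph if there are $L$ maximum matchings, not necessarily distinct, such that each vertex of $F$ is exposed by at least one of them. An *allocation* for $F\subseteq D$ consists of nonnegative integers $x(a,C)$, for $a\in A$ adjacent to a bin $C$, and $\sigma(C)$, for each bin $C$, such that

$$
\sum_C x(a,C)=L,\qquad \sum_a x(a,C)+\sigma(C)=L-|F\cap C|. \tag{1}
$$

Its *support* has an edge $aC$ when $x(a,C)>0$, and an edge from an extra node $*$ to $C$ when $\sigma(C)>0$.

We keep a *recorded graph* $H'\subseteq H$, its decomposition, and a set $F$ that is fundable in $H'$. Initially $F$ is empty. Bins refer to $H'$ unless stated otherwise. A vertex becomes *live* when it enters $F$, and remains live until step (S1) below ends that status. A live vertex is *checked* or *unchecked*, and starts unchecked.

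**Starting an epoch.**

- **(S1)** Set $H'\leftarrow H$, and compute a maximum matching $M$ and the decomposition. An old bin *breaks* if it is not contained in a new bin. If a broken bin has live vertices, open a panel consisting of them. They leave $F$ and cease to be live or checked.
- **(S2)** Replace $F$ by a fundable set that retains as many vertices of $F$ as possible and, subject to this, is as large as possible.
- **(S3)** Compute an allocation for $F$ whose support is a forest. If $x(a,C)>L/2$, fix a neighbor $\theta(a)\in C$, the *partner* of $a$. Vertices of $A$ without a partner are *thin*. The partner $\theta(u)$ of $u\in U$ is its mate in $M$. In each bin with $\sigma(C)>L/2$, fix one vertex as a *seed*.
- **(S4)** Let $Y$ be the smallest union of bins that contains all seeds and contains $\theta(a)$ for every $a\in N(Y)$ that has a partner. Here $N(Y)$ is the set of $H'$-neighbors of $Y$ outside $Y$. The blocks are the bins in $Y$, and the IN vertices are $N(Y)$.

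**Inserting an edge $e$.** We add $e$ to $H$ and apply the update rule.

- *Removal rule.* Remove from the barrier every block containing an end of $e$, and leave the IN vertices unchanged. The epoch ends once more than $K/2$ blocks have been removed.
- *Closure rule.* If $\nu(H'+e)>\nu(H')$, the epoch ends. Otherwise add $e$ to $H'$, update the decomposition, and update the barrier by (S4), with the same seeds and partners. Then add the vertices of $Y\setminus F$ to $F$ one at a time. The epoch ends once $(L+1)/2$ vertices have been added in this way during it.

When an epoch ends, any edges waiting for insertion are added to $H$ and a new epoch starts.

**Checking.** Before each round we check all OUT vertices, as in lines 3–6 of Algorithm 1. This preserves the following invariant:

$$\text{no edge of $G$ joins checked vertices in different bins.} \tag{2}$$

## 3 Proofs and Pseudocode for Gap Halving

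```
Algorithm 1: GapHalving(H, K)

 1  open the panel V and start the first epoch
 2  for t = 1, ..., T:
 3      while some OUT vertex u is unchecked:
 4          search the list of u for a checked neighbor v in another bin
 5          if there is none: mark u checked
 6          else: mark v unchecked and insert uv
 7      choose partition (j, r) with probability 2^(-j)/R and refine it
 8      for each item (P, v, ±) that moved:
 9          find all neighbors u of v for which uv has just received a
            strike in P, say its kth, and the coin (P, uv, k) is heads
10      insert the edges found in line 9
11  return a maximum matching of H
```

In this section we assume that all subroutines return correct answers.

### 3.1 Proofs for Barrier Maintenance

**Lemma 3.** *A set $F\subseteq D$ is fundable if and only if it has an allocation.*

*Proof.* Given the $L$ matchings, let $x(a,C)$ count those that match $a$ into $C$. By Fact 1, exactly $L-\sum_a x(a,C)$ of them expose a vertex of $C$, and each exposes only one. This number is therefore at least $|F\cap C|$, so (1) defines $\sigma(C)\ge0$.

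Conversely, view $x$ as a bipartite multigraph. Every $a$ has degree $L$ and every bin has degree at most $L$. By König's edge-coloring theorem, it splits into $L$ matchings, each covering $A$. Exactly $|F\cap C|+\sigma(C)$ of them miss $C$. Reserve one of these for each vertex of $F\cap C$, and call the others *spare* for $C$. By Fact 1, the $L$ matchings extend to maximum matchings in which each reserved matching exposes its vertex. ∎

**Lemma 4.** *Let $H'\subseteq H$ and $g=\nu(H)-\nu(H')$, and let $F$ be fundable in $H'$. Then some $F'\subseteq F$ with $|F\setminus F'|\le2Lg$ is fundable in $H$, and every bin of $H'$ that meets $F'$ lies in a bin of $H$.*

*Proof.* By induction, we may assume $H=H'+e$. If $g=0$, maximum matchings remain maximum and $D$ only grows. Bins are connected, so we can take $F'=F$.

If $g=1$, augment each of the $L$ matchings along an augmenting path. Each covers two more vertices. Deleting these vertices from $F$ gives a fundable set $F'$.

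Let $v\in F'$ lie in a bin $C$ of $H'$, and let $M$ be a maximum matching of $H$ exposing $v$. Then $e\in M$, and $M-e$ is maximum in $H'$. By Fact 1, $M-e$ matches $C-v$ perfectly inside $C$. We can replace that part of $M$ by a perfect matching of $C-v'$, for any $v'\in C$. Thus every vertex of $C$ is exposed by some maximum matching of $H$, and $C$ lies in one bin of $H$. ∎

**Lemma 5.** *After (S3), the number of seeds minus the number of thin vertices is at least $\operatorname{def}(H')-K/2$.*

*Proof.* Delete $*$ from the support and consider one of the resulting trees. Since the support was a forest, at most one bin of this tree has positive $\sigma$. Write $\sigma$ for that value, or zero if there is none.

Let $\rho$ be the number of bins in the tree minus its number of $A$-vertices. Let $s\in\{0,1\}$ count its seeds, $\tau$ its thin vertices, and $f$ the vertices of $F$ in its bins. By (1), $f=\rho L-\sigma$. We claim that

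$$\rho-s+\tau\le 2f/L. \tag{3}$$

If some $a$ has degree one, it sends $L$ to a bin, which then has no other edge. In this case $\rho=s=\tau=f=0$.

Otherwise, counting the edges of the tree gives $\sum_a(\deg a-2)=\rho-1$, with all terms nonnegative. A vertex of degree two has a partner because $L$ is odd. Hence $\tau\le\rho-1$, and the left side of (3) is at most $2\rho-1-s$. If $s=1$, then $f\ge(\rho-1)L$. If $s=0$, then $f\ge(\rho-\frac12)L$. Both cases give (3).

Sum (3) over the trees. The values $\rho$ sum to $\operatorname{def}(H')$, and $2|F|/L\le2n/L\le K/2$. ∎

**Lemma 6.** *Let $F_0$ be the set chosen in (S2). For every recorded graph $H'$ of the epoch:*

1. *The barrier (S4) is well defined and valid for $H'$, and its value is at least $\operatorname{def}(H')-K/2$.*
2. *The set $F_0\cup X$ is fundable in $H'$ whenever $X\subseteq Y$ and $|X|\le(L+1)/2$.*

*Moreover, $Y$ only grows during the epoch, and initially $Y\subseteq F_0$.*

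*Proof.* Convert the allocation of (S3) into $L$ maximum matchings as in Lemma 3, with the following choices. Use $M$ on $U$. Use the edge $a\theta(a)$ whenever $a$ is matched into the bin of its partner. In a bin with a seed, let the spare matchings expose the seed. Every edge $v\theta(v)$ then lies in at least $(L+1)/2$ of the matchings.

The matching number of $H'$ is constant during the epoch, so these matchings remain maximum. By Fact 1 and the first part of the proof of Lemma 3, they give an allocation $(x',\sigma')$ for $F_0$ in the current $H'$ with two properties:

- If $a$ is in the current set $A$ and has a partner, then $\theta(a)$ lies in a bin $C$ with $x'(a,C)\ge(L+1)/2$.
- A bin containing $s$ seeds has $\sigma'\ge s(L+1)/2$.

The second holds because a maximum matching exposes at most one vertex per bin, so the reserved and spare matchings counted in one bin are distinct.

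The first property shows that (S4) is well defined. Every $H'$-edge at an OUT vertex stays in its block or ends at an IN vertex, so the barrier is valid.

By (1), a bin cannot receive two contributions exceeding $L/2$. Hence the seeds and the partners of vertices of $N(Y)$ all lie in distinct blocks. Since $D$ only grows, every vertex of $N(Y)$ without a partner is one of the original thin vertices. Lemma 5 now gives the bound on the value.

For each $v\in Y$ there is a sequence

$$C_0,a_1,C_1,\dots,a_k,C_k$$

of distinct bins and $A$-vertices such that $C_0$ contains a seed, $a_i$ is adjacent to $C_{i-1}$, $\theta(a_i)\in C_i$, and $v\in C_k$. To fund $v$, decrease $\sigma'(C_0)$ by one, and for each $i$ move one unit from $x'(a_i,C_i)$ to $x'(a_i,C_{i-1})$. This gives (1) with $v$ added to the set.

Do this for all $v\in X\setminus F_0$. Each quantity that decreases starts at $(L+1)/2$ or more and decreases at most once per vertex. This proves item 2. Since $F_0$ is a maximal fundable set, item 2 also gives $Y\subseteq F_0$ at the start.

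Finally, when an edge is added to $H'$, every bin remains inside a bin. Each $a_i$ either stays in $A$ or enters $D$. In the second case, $C_{i-1}$, $a_i$, and $C_i$ lie in one bin. So $v$ remains in $Y$. ∎

*Proof of Lemma 2.*

**Part (a).** By Lemma 6, $F$ is always fundable in $H'$. Whenever line 3 is reached, all OUT vertices are in $F$ and hence live. Invariant (2) survives the merging of bins, and the vertices of broken bins cease to be checked. So the barrier is clean when the loop ends.

Under the closure rule, $H'=H$ in every round and Lemma 6 gives the other claims. Under the removal rule, edges of $H\setminus H'$ have no OUT end, and removing blocks preserves validity for $H'$. The value is at least $\operatorname{def}(H')-K/2-K/2\ge\operatorname{def}(H)-K$.

**Part (b).** By Lemma 4, steps (S1) and (S2) together remove at most $2Lg$ vertices from $F$, where $g$ is the increase in $\nu(H')$. These increases sum to less than $2K$. So there are at most $4KL\le20n$ removals from $F$ in the phase, and at most $21n$ entries.

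Every period of liveness begins with an entry, and every membership in a panel other than $V$ ends such a period. The panels therefore have total size at most $22n$.

Two vertices that share a block in some round are live and lie in one bin. Until their bin breaks, they are either in the same block or both UNLABELED, so their charge is zero. When it breaks, they enter the same panel.

**Part (c).** Consider the edges inserted in line 6 between two consecutive updates of $H'$. Under the closure rule there is at most one.

Under the removal rule, inserting $uv$ leaves both ends unchecked and takes both bins out of the barrier for the rest of the epoch. So these edges are vertex-disjoint. They also form a forest on the bins, because the bin of $u$ meets no earlier such edge. All their ends are live.

At the next update of $H'$, an edge with an end in a broken bin is charged to that end, which ceases to be live. There are at most $21n$ such charges.

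Each other edge has both its bins contained in one new bin. As these edges form a forest, the number of bins with a live vertex drops by at least their number. That quantity increases only when a vertex becomes live, so there are at most $21n$ of these edges as well. At most $n$ edges follow the last update.

Thus line 6 runs $O(n)$ times. Line 5 runs at most once for each period of liveness and each execution of line 6.

**Part (d).** Under the closure rule, fewer than $2K$ epochs end because the matching number increases. Every other completed epoch accounts for at least $L/2$ of the $21n$ entries into $F$, so there are at most $11K$ of them. Under the removal rule, a completed epoch contains more than $K/4$ insertions.

After the start of an epoch, labels change only in the order UNLABELED, IN, OUT under the closure rule. They change only from OUT to UNLABELED under the removal rule.

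It remains to bound the time. Step (S1) uses Facts 4 and 5. For (S2), let every $a\in A$ ship $L$ units to adjacent bins, with bin $C$ receiving $y_C\le L$. By Lemma 3, any $\min\{|C|,L-y_C\}$ vertices of $C$ can then be funded. It therefore suffices to maximize

$$\sum_C\Big((n+1)\min\{|F\cap C|,\,L-y_C\}+\min\{|C|,\,L-y_C\}\Big).$$

Each term is concave with at most three linear pieces. This is a minimum-cost flow problem of size $O(n+|H|)$, which Fact 6 solves.

For (S3), shift units alternately up and down around a cycle of the support until one of its edges vanishes. This preserves (1). Dynamic trees [24] remove all cycles in near-linear time.

Under the closure rule, Fact 4 maintains the decomposition. If an edge increases the matching number, we undo its effect on the search. We maintain $Y$ by propagating along edges of $H'$. An edge from $Y$ to $v\in D$ adds $v$ to $Y$. An edge from $Y$ to $a\in A$ labels $a$ IN and adds its partner, if it has one, to $Y$. An edge is examined only when it is inserted or when an end enters $D$ or $Y$. This takes near-linear time per epoch. ∎

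### 3.2 Proofs for Edge Sampling

Whenever an item moves, it appends a *record* to its history for that partition. The record holds the round, the item's signed label, and the signed label of the part that stayed.

**Lemma 7.** *There are $O(n\log^3n)$ moves in a phase. The panels and histories can be encoded in $\Lambda=O(n\log^4n)$ bits. They determine the strikes of any pair in any panel, which can be read off in polylogarithmic time. Maintaining them takes $\widetilde O(n)$ time per epoch and polylogarithmic time per round.*

*Proof.* A move at least halves the size of the item's class. So an item moves at most $\log_2(2n)$ times in each of the $JR=O(\log^2n)$ partitions. There are at most $44n$ items, and a record has $O(\log n)$ bits. This gives the first two claims.

Items in the same class have identical histories. When two items are separated, at least one moves, and their histories first differ in that round. The one or two records of that round give both signed labels. Comparing the histories of $(P,u,+)$ and $(P,v,-)$ in each partition therefore reveals all strikes of $uv$ in $P$.

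For each partition, keep a list of the items that are new or have changed label since its last refinement. The unlisted items of a class share one signed label. To refine, sort the listed items into their parts. The unlisted items need to be touched only if their part moves, in which case the staying part is at least as large and consists of listed items. The time is thus near-linear in the length of the list. By Lemma 2(d), each item is listed $O(1)$ times per epoch in each partition. ∎

Every newly separated pair has an item that moved. Hence lines 8–9 find all edges that the sampling rule selects.

**Lemma 8.** *With probability at least $1-n^{-2}$, at most $20h\Lambda=O(n\log^5n)$ strikes against edges of $G$ have a coin that is heads.*

*Proof.* We may assume $\Lambda\ge n$. Fix one of the at most $2^\Lambda$ encodings. Together with $G$, it determines the set $S_k$ of pairs $(P,e)$, with $e\in E$, that have at least $k$ strikes. For this fixed encoding and each $k\le2h$, consider two events that depend only on the coins:

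1. $p_k|S_{k+1}|>2\Lambda$, and the $k$th coins of all members of $S_{k+1}$ are tails.
2. $p_k|S_k|\le4\Lambda$, and more than $10\Lambda$ members of $S_k$ have $k$th coin heads.

The first has probability at most $e^{-2\Lambda}$. By the exponential moment bound, the second has probability at most $e^{(e-1)4\Lambda-10\Lambda}\le e^{-2\Lambda}$. With probability at least $1-n^{-2}$, neither event occurs for any encoding or any $k$.

Now take the encoding of the actual execution, however it depends on the coins. A member of $S_{k+1}$ was not inserted at its $k$th strike, so its $k$th coin is tails. Since event 1 does not occur,

$$p_{k+1}|S_{k+1}|=2p_k|S_{k+1}|\le4\Lambda\qquad(1\le k<2h).$$

Also $|S_1|\le\sum_P|P|^2/2\le11n^2$, so $p_1|S_1|\le22$. Since event 2 does not occur, each $k$ contributes at most $10\Lambda$ heads. ∎

The next lemma shows that these few insertions keep every edge from accumulating much negative charge.

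**Lemma 9.** *With probability at least $1-n^{-2}$, the following holds for every panel $P$ and every edge $uv$ of $G$ inside $P$. Over any interval of rounds that starts at the opening of $P$ and in which $u$ and $v$ never share a block, the total charge of $uv$ is at least $-R/4$.*

*Proof.* Fix a panel index and an edge. Call a round after the opening *active* if $\ell(u)+\ell(v)\neq0$, and *negative* if $\ell(u)+\ell(v)=1$. In an interval as in the statement, inactive rounds have charge zero and negative rounds have charge $-1$. By cleanliness, the other active rounds have charge at least $1$.

It therefore suffices to show, for each $i$ with $R/4<i\le T$, that fewer than $i/2$ of the first $i$ active rounds are negative.

Choose $j$ with $R/8<i2^{-j}\le R/4$. Then $1\le j\le J$. Whether a round is active is decided before its partition is chosen. So each active round, independently with probability $2^{-j}$, chooses a partition with first index $j$. By the Chernoff bound, except with probability $e^{-R/12}$, at most $R/2$ of the first $i$ active rounds do so.

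In that case, throughout these rounds, at least $R/2$ partitions with first index $j$ have not yet separated $uv$. Each negative round among them then produces a strike with conditional probability at least $2^{-j}/2$.

Let $Z$ be the number of strikes in the first $i$ active rounds, and let $Q$ be the sum of their conditional strike probabilities. If at least $i/2$ of the rounds are negative, then $Q\ge i2^{-j}/4>R/32$.

Since $(1-q/2)e^{q/2}\le1$, the running value of $2^{-Z}e^{Q/2}$ is a supermartingale starting at $1$. We always have $Z\le2h$. Markov's inequality gives

$$\Pr[Q>R/32]\le2^{2h}e^{-R/64}.$$

As $R\ge1000h$, a union bound over at most $22n$ panels, $n^2$ edges, and $T$ values of $i$ completes the proof. ∎

### 3.3 Correctness

**Theorem 1.** *With probability at least $1-n^{-2}$, Gap Halving returns a matching with more than $\nu(G)-K$ edges.*

*Proof.* Assume the event of Lemma 9. Let $M^*$ be a maximum matching of $G$, and write $d_t$ for the charge in round $t$.

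Fix $uv\in M^*$. From the opening of $V$ until $u$ and $v$ first share a block, its total charge is at least $-R/4$. By Lemma 2(b), its charge is then zero until a panel containing both ends is opened. We repeat the argument with that panel.

So the total charge of $uv$ is at least $-R/4$ times the number of panels containing both its ends. The edges of $M^*$ are disjoint and the panels have total size at most $22n$. Hence

$$\sum_{t=1}^T\sum_{e\in M^*}d_t(e)\ \ge\ -\frac{11Rn}{4}. \tag{4}$$

Suppose that $\nu(G)-\nu(H)\ge K$ at the end, and therefore throughout. By Lemmas 1 and 2(a), in every round

$$\sum_{e\in M^*}d_t(e)\le\operatorname{def}(G)-\operatorname{def}(H)+K\le-K.$$

The left side of (4) is then at most $-KT\le-3Rn$, a contradiction. ∎

## 4 Our Full Quantum-Classical Matching Algorithm

Start with the empty matching, and let $K$ be the largest power of two that is at most $n/2$. Run Gap Halving, replace $H$ by its output, and halve $K$. Stop after the phase with $K=1$.

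### 4.1 Running-time contributions

**Lemma 10.** *On the event of Lemma 8, a phase takes $\widetilde O(n^{3/2})$ quantum time and $n^{3/2+o(1)}$ classical time, given oracle access to the coins.*

*Proof.* By Lemmas 2(c) and 7, lines 4 and 9 start $\widetilde O(n)$ searches. By Lemmas 2(c) and 8, they return $\widetilde O(n)$ entries in total, since one strike is reported at most four times.

The predicate in line 4 reads the checked flags and bin names. The predicate in line 9 reads a sorted copy of the panel, the histories of two items, and one coin. Both take polylogarithmic time with QRAM. By Fact 2, all searches together take $\widetilde O(n^{3/2})$ time.

We have $|H|=\widetilde O(n)$ throughout. By Lemma 2(d), there are $O(K)$ epochs if $K\le\sqrt n$ and $\widetilde O(n/K)$ otherwise. In both cases there are $\widetilde O(\sqrt n)$. By Lemmas 2(d) and 7, each takes $n^{1+o(1)}$ time, including its QRAM writes. The $T$ rounds add $\widetilde O(n)$. ∎

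### 4.2 Proof of the main theorem

**Theorem 2.** *Let $G$ be a simple $n$-vertex graph given by an adjacency-matrix or adjacency-list oracle. For every constant $c>0$, a quantum algorithm in the QRAM model returns a maximum matching of $G$ with probability at least $1-n^{-c}$. It runs in $n^{3/2+o(1)}$ time and makes $\widetilde O(n^{3/2})$ queries.*

*Proof.* Amplify the subroutines so that, with probability $1-o(1)$, none of their polynomially many calls fails. The first phase meets its precondition because $\nu(G)\le n/2<2K$. By Theorem 1, each phase establishes the precondition of the next. The last leaves a gap below $1$, so its output is maximum.

There are $O(\log n)$ phases. With probability $1-o(1)$, all of them are correct and obey Lemma 10. Abort the algorithm if it exceeds those bounds.

The coins are obtained from a uniformly random string of polynomial length. Fact 3 removes that oracle with polylogarithmic overhead. Finally, repeat the algorithm $O(\log n)$ times, verify each output against $G$, and return the largest matching. ∎

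**Dependence on [22].** Under the closure rule, we can update the maximum matching with one Edmonds search per augmentation. A phase then takes $Kn^{1+o(1)}$ classical time without [22]. Under the removal rule, the Micali–Vazirani algorithm gives $\widetilde O(n^{3/2})$ time per epoch, or $\widetilde O(n^{5/2}/K)$ per phase. Switching rules at $K=n^{3/4}$ gives $n^{7/4+o(1)}$ time overall.

### 4.3 Integer weights

**Theorem 3.** *Suppose the oracle also returns edge weights in $\{1,\dots,W\}$, where $W\le n^{O(1)}$. A maximum-weight matching can be found with high probability in $Wn^{3/2+o(1)}$ quantum time.*

*Proof.* We implement the $W$ iterations of the primal-dual algorithm in Fact 7. The vertex duals and the root blossom of each vertex are kept in QRAM. We can thus test in polylogarithmic time whether an edge belongs to the contracted graph $G^*$ of that fact.

For step (i), form a graph $G^\sharp$ on at most $2n$ vertices. Keep the edges of $G$ that belong to $G^*$. For each root blossom with vertices $v_1,\dots,v_s$, add $s-1$ new vertices, the $i$th of which is adjacent only to $v_i$ and $v_{i+1}$.

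Contracting a degree-two vertex with its two neighbors lowers the matching number by exactly one. Hence $\nu(G^\sharp)-\nu(G^*)$ is the number of new vertices. The same identity holds if both graphs are restricted to any common subset of the edges of $G$.

Apply Theorem 2 to $G^\sharp$. By the identity, the $O(n)$ edges of $G$ in its output contain a maximum matching of $G^*$, which Fact 5 extracts. Its symmetric difference with the current matching supplies the required augmenting paths.

For step (ii), run Edmonds' search and supply its edges by Grover search. For each vertex $u$ that becomes OUT, repeatedly find and process an edge of $G^*$ at $u$ whose other end is neither IN nor in the same blossom. Stop when there is none.

Each success grows the forest or shrinks a blossom, so there are $O(n)$ searches. No edge from an OUT vertex to an UNLABELED vertex can remain. An edge between different OUT blossoms would have been found from whichever end finished later. So the search is complete.

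Step (iii) takes $\widetilde O(n)$ time. Each iteration therefore takes $n^{3/2+o(1)}$ time. ∎

On dense graphs, Theorem 3 is sublinear in the input size when $W\le n^{1/2-\varepsilon}$, for any fixed $\varepsilon>0$. It improves on the bound that [21] gives for maximum-weight matching when $W\le n^{5/6-\varepsilon}$.

## 5 Discussion and Open Problems

Our results do not give a sublinear algorithm for maximum-weight *perfect* matching with logarithmic dependence on $W$. Lemma 8 uses the fact that an edge of $H$ never has negative charge again. In a weighted search, a known edge can gain and lose slack repeatedly. Whether $n^{3/2+o(1)}\log W$ time is achievable remains open.

In the adjacency-list model, combining Theorem 2 with [22] gives $\min\{n+m,\,n^{3/2}\}^{1+o(1)}$ time. A natural target for connected graphs of intermediate density is $(mn)^{1/2+o(1)}$. Reaching it with our approach would require maintaining the barrier without $\widetilde O(\sqrt n)$ global recomputations.

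## References

1. A. Ambainis and R. Špalek. Quantum algorithms for matching and network flows. STACS 2006.
2. S. Apers and R. de Wolf. Quantum speedup for graph sparsification, cut approximation, and Laplacian solving. *SIAM J. Comput.*, 2022.
3. S. Assadi. A simple $(1-\varepsilon)$-approximation semi-streaming algorithm for maximum (weight) matching. SOSA 2024.
4. A. Berzina, A. Dubrovsky, R. Freivalds, L. Lace, and O. Scegulnaja. Quantum query complexity for some graph problems. SOFSEM 2004.
5. J. Blikstad, J. van den Brand, Y. Efron, S. Mukhopadhyay, and D. Nanongkai. Nearly optimal communication and query complexity of bipartite matching. FOCS 2022.
6. A. Blumer, A. Ehrenfeucht, D. Haussler, and M. Warmuth. Occam's razor. *Inform. Process. Lett.*, 1987.
7. L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, and S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.
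8. K. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. *J. ACM*, 1995.
9. S. Dörn. Quantum algorithms for matching problems. *Theory Comput. Syst.*, 2009.
10. M. Boyer, G. Brassard, P. Høyer, and A. Tapp. Tight bounds on quantum searching. *Fortschr. Phys.*, 1998.
11. C. Dürr, M. Heiligman, P. Høyer, and M. Mhalla. Quantum query complexity of some graph problems. *SIAM J. Comput.*, 2006.
12. J. Edmonds. Paths, trees, and flowers. *Canad. J. Math.*, 1965.
13. M. Gupta and R. Peng. Fully dynamic $(1+\epsilon)$-approximate matchings. FOCS 2013.
14. J. Hopcroft. An $n\log n$ algorithm for minimizing states in a finite automaton. In *Theory of Machines and Computations*, 1971.
15. S. Kimmel and R. T. Witter. A query-efficient quantum algorithm for maximum matching on general graphs. WADS 2021.
16. J. K. Lenstra, D. Shmoys, and É. Tardos. Approximation algorithms for scheduling unrelated parallel machines. *Math. Program.*, 1990.
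17. G. Z. Li, J. Li, and J. Zhang. Maximum cardinality matching in $n^{2+o(1)}$ time. arXiv:2610.40591.
18. L. Lovász and M. Plummer. *Matching Theory*. North-Holland, 1986.
19. T. Lu, R. Ren, S. Liu, and K. Tang. Tight quantum query bounds for maximum matching. arXiv:2612.43555.
20. S. Micali and V. Vazirani. An $O(\sqrt{|V|}\,|E|)$ algorithm for finding maximum matching in general graphs. FOCS 1980.
21. K. Mirsohi, S. Irani, and M. T. Goodrich. A quantum scaling algorithm for maximum-weight perfect matching in general graphs. arXiv:2609.39457.
22. OpenAI. Almost-linear-time maximum-cardinality matching in general graphs. Preprint, github.com/openai/math, September 2026.
23. S. Pettie. A simple reduction from maximum weight matching to maximum cardinality matching. *Inform. Process. Lett.*, 2012.
24. D. Sleator and R. Tarjan. A data structure for dynamic trees. *J. Comput. Syst. Sci.*, 1983.
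25. R. Tarjan. *Data Structures and Network Algorithms*. SIAM, 1983.
26. S. Zhang. On the power of Ambainis's lower bounds. ICALP 2004.

## A Previous Work

The time bounds in [1, 9, 21] accelerate the searches inside classical augmenting-path algorithms and pay for a search of the graph in every iteration. The query bounds in [5, 15, 19] do not charge for deciding what to query next.

| Problem | Resource | Quantum bound | Reference |
|---|---|---|---|
| Bipartite matching | time | $\widetilde O(n\sqrt{m+n})$ | [1] |
| General matching | time | $\widetilde O(n\sqrt m)$ | [9] |
| Weighted bipartite matching | time | $\widetilde O(Wn\sqrt m)$ | [9] |
| Weighted general perfect matching | time | $\widetilde O(nm^{2/3}\log W)$ for $m\ge n^{3/2}$ | [21] |
| General matching | matrix queries | $O(n^{7/4})$ | [15] |
| Bipartite matching | matrix queries | $\widetilde O(n^{3/2})$ | [5] |
| General matching | matrix queries | $\widetilde O(n^{3/2})$ | [19] |
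| Bipartite matching | matrix queries | $\Omega(n^{3/2})$ | [4, 26] |
| **General matching** | **time** | $n^{3/2+o(1)}$ | Theorem 2 |
| **Weighted general matching** | **time** | $Wn^{3/2+o(1)}$ | Theorem 3 |

*Table 2: Selected quantum bounds for matching.*

## B Imported Facts

**Fact 2 (Grover search [10]).** Given a predicate on at most $n$ entries that is computable in polylogarithmic time, one can find a marked entry, or report that there is none, in $\widetilde O(\sqrt n)$ time. By repetition, all $k$ marked entries can be found in $\widetilde O((k+1)\sqrt n)$ time. The error can be made any inverse polynomial.

**Fact 3 (Random strings [2]).** A quantum algorithm that runs in time $q$ and queries a uniformly random string of length $q^{O(1)}$ can be simulated without that string in $\widetilde O(q)$ time, using $\widetilde O(q)$ bits of QRAM.

**Fact 4 (Edmonds' search [12, 18, 25]).** Run from the exposed vertices of a maximum matching of $H$, Edmonds' search computes $D$, $A$, and the bins in $\widetilde O(n+|H|)$ time. It may process edges in any order. It therefore maintains this decomposition under edge insertions, within the same total time, until it detects an insertion that increases the matching number.

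**Fact 5 (Sparse matching [22]).** A maximum matching of an explicit simple graph with $p$ vertices and edges in total can be found in $p^{1+o(1)}$ classical time, with probability at least $2/3$. Repetition reduces the error to any inverse polynomial.

**Fact 6 (Minimum-cost flow [7]).** In a network of size $p$ whose demands, capacities, and costs are integers of magnitude $p^{O(1)}$, an integral minimum-cost flow can be found with high probability in $p^{1+o(1)}$ classical time.

**Fact 7 (Small weights [23]).** For weights $w(e)\in\{1,\dots,W\}$, the primal-dual algorithm finds a maximum-weight matching in $W$ iterations. It maintains a matching, nested blossoms, and duals, starting from vertex duals $y=W/2$. Let $G^*$ have the root blossoms, including single vertices, as its nodes. Its edges are the edges $uv$ between different root blossoms with $y(u)+y(v)=w(uv)$. An iteration has three steps:

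- (i) Augment the current matching to a maximum matching of $G^*$.
- (ii) Run Edmonds' search in $G^*$ to completion, shrinking the blossoms it finds.
- (iii) Adjust the duals according to the labels and dissolve root blossoms whose dual is zero.

Step (iii), and lifting disjoint augmenting paths through the blossoms, take $\widetilde O(n)$ time.
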